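\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[T1]{fontenc}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[subsection]{Remark}
\newtheorem{example}[subsection]{Example}
\numberwithin{equation}{subsection}

\newcommand{\sO}{\mathscr O}
\newcommand{\sF}{\mathscr F}
\newcommand{\sG}{\mathscr G}
\newcommand{\sK}{\mathscr K}
\newcommand{\sH}{\mathscr H}
\newcommand{\sT}{\mathscr T}
\newcommand{\cC}{\mathcal C}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bF}{\mathbb F}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\oK}{\overline K}
\newcommand{\spec}{\operatorname{Spec}}

\title[Wild ramification and $p$-torsion sheaves]{Wild ramification for the cohomology of $p$-torsion \'etale sheaves over $p$-adic fields}
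\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be any variety over a $p$-adic field. We bound the upper ramification of each compactly supported cohomology group of a constructible $\bZ/p^n$-sheaf on $X$ by the ramification of its stalks, up to an additive term which depends neither on the rank nor on the monodromy of the sheaf. For a semi-stable pair and $\bF_p$-coefficients, this gives the bound of Leal's conjecture in the excluded case $\ell=p$, up to an explicit constant depending only on $p$ and on the dimension. We deduce an asymptotically optimal bound for the ramification of torsion cohomology along $p$-adic Lie towers.
\end{abstract}
\maketitle

This article is about the Galois action on the cohomology of a $p$-torsion \'etale sheaf on a variety over a $p$-adic field. We ask how much more ramified than the sheaf this action can be.

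Let $K$ be a complete discrete valuation field of characteristic $0$ with perfect residue field of characteristic $p>0$. Let $e_K$ be its absolute ramification index, $\oK$ an algebraic closure and $G_K$ the Galois group of $\oK$ over $K$. For a finite $G_K$-module $V$, let $\rho_K(V)$ be the infimum of the $a>0$ such that the upper numbering ramification subgroup of index $e_Ka$ acts trivially on $V$. Thus $\rho_K(V)$ is the largest logarithmic slope of $V$, measured with the valuation for which $v(p)=1$.

For coefficients of characteristic $\ell\neq p$, Leal \cite{Leal} conjectured that the slopes of each cohomology group of a locally constant sheaf on a proper semi-stable pair, tame along the horizontal divisor, are at most the largest Abbes--Saito logarithmic slope of the sheaf along the special fiber. In equal characteristic, she treated rank one sheaves on relative curves. Over a trait coming from a curve, Hu and Teyssier \cite{HT} proved the conjecture for smooth families, and Hu \cite{Hu} for semi-stable families. These results are instances of a question recorded in \cite{Tey}: can the wild ramification of a direct image be bounded in terms of that of the sheaf and that of the morphism?

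For $\ell=p$, the problem goes back to Fontaine \cite{Fo85}. He conjectured that
\[
\rho_K\big(H^i(X_{\oK},\bZ/p^n)\big)\leq n+\frac{i}{p-1}-\frac1{e_K}
\]
if $X$ is proper with good reduction. This was proved for $e_K=1$ and $i<p-1$ by Fontaine and Abrashkin \cite{Fo93,Ab}. Hattori \cite{Ha} and Caruso and Liu \cite{CL} bounded the ramification of torsion semi-stable representations. \v Coupek \cite{Co} obtained a bound for $H^i(X_{\oK},\bF_p)$ for all $e_K$ and $i$, when $p>2$ and $X$ has good reduction. These works concern the constant sheaf, or representations with bounded Hodge--Tate weights. They give no uniform control on the cohomology of wildly ramified sheaves, since the reduction of a trivializing covering is not controlled.

Let $\sF$ be a constructible sheaf on a $K$-scheme $X$ of finite type. We measure its wild ramification by
\[
\rho(\sF)=\sup_{K',\,x}\rho_{K'}(\sF_{\bar x}),
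\]
where $K'$ runs over the complete discretely valued extensions of $K$ with perfect residue field, and $x$ over $X(K')$. This number is finite (\ref{devissage}). Put $\nu(n)=n-1+\lceil\log_2n\rceil$. Our main result is the following.

\begin{theorem}\label{main}
Let $X$ be a separated $K$-scheme of finite type and let $\Sigma$ be a finite stratification of $X$. There is a constant $c(X,\Sigma)$ such that, for every $n\geq1$, every constructible sheaf of $\bZ/p^n$-modules $\sF$ which is locally constant on the strata, and every $i$, we have
\[
\rho_K\big(H^i_c(X_{\oK},\sF)\big)\leq\rho(\sF)+\nu(n)+c(X,\Sigma).
\]
\end{theorem}

Nothing is assumed on the singularities or on the reduction of $X$, on $p$, on $e_K$, or on the rank of $\sF$. In the setting of Leal's conjecture, only the generic points of the boundary matter and the constant is universal.

\begin{theorem}\label{semistable}
Let $(X,D)$ be a proper semi-stable pair of relative dimension $d$ over $\sO_K$, with horizontal divisor $D$ \textup{(\ref{pairs})}. Let $\sF$ be a locally constant and constructible sheaf of $\bF_p$-modules on $X^\circ=X_K\setminus D_K$. Let $e_Kr$ be the largest logarithmic slope of $\sF$ at the generic points of the special fiber. Let $p^h$ be the largest power of $p$ dividing the order of the local monodromy of $\sF$ along a component of $D_K$, with $h=0$ if $D$ is empty. Then, for every $i$,
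\[
\rho_K\big(H^i_c(X^\circ_{\oK},\sF)\big)\leq\max(r,h)+c(p,d),
\]
where $c(p,d)=(4d+3)(2k+2)+5$ and $k=\lceil(d+2)(2d+1+\ln(80p(d+1)))\rceil$.
\end{theorem}

When the horizontal monodromy has order prime to $p$, this is Leal's bound up to the term $c(p,d)$. Some positive term is needed, already for the constant sheaf on a Tate curve. Our value of $c(p,d)$ is far from optimal: for the constant sheaf and good reduction, the bound of \cite{Co} is better. We prove nothing here about Leal's conjecture for $\ell\neq p$.

Since Theorem \ref{main} is uniform in the sheaf, it applies to all the levels of an infinite tower at once.

\begin{corollary}\label{tower}
Let $X$ be a separated $K$-scheme of finite type and let $\sT$ be a lisse $\bZ_p$-sheaf on $X$. There is a constant $c$ with the following property. For all $m,n\geq1$, every finite \'etale covering $X_m\to X$ split by a Galois covering with the same monodromy as $\sT/p^m$, and every $i$, we have
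\[
\rho_K\big(H^i_c(X_{m,\oK},\bZ/p^n)\big)\leq m+n+\log_2(mn)+c.
\]
\end{corollary}

This applies for instance to Shimura varieties with growing level at $p$. The term $m+n$ is optimal (Example \ref{sharp}). By a theorem of Sen \cite{Sen}, the reduction modulo $p^{m+n}$ of a fixed $p$-adic representation has $\rho_K\leq m+n+O(1)$. So the cohomology of the tower obeys almost the same bound as a single representation, although its rank is in general unbounded.

We now describe the proof. The arguments of \cite{HT,Hu} bound the ramification of the stalks of the nearby cycles. For $\ell=p$ these stalks have unbounded ramification (Remark \ref{nolocal}), so we replace $\sF$ by $\sF\otimes\sO^+/p$, using the primitive comparison theorem of Faltings and Scholze. The proof of Theorem \ref{semistable} then has three steps. First, a covering with Abbes--Saito conductor at most $N$ has very small different after extracting the $p^{N+k}$-th roots of the coordinates, where $k$ does not depend on the covering. Second, we consider the part of Faltings' site formed by the coverings with conductor at most $N$. Unlike a bound on the degree or on the different, a bound on the conductor is preserved by fiber products, so this is again a site. We show that cohomology is killed locally, up to a small power of $p$, by increasing $N$ by a fixed amount. It follows that $H^i_c\otimes\sO_{\oK}/p$ nearly descends, with its Frobenius, to an explicit Kummer extension $L$ of $K$. Third, such a descent bounds the ramification of $H^i_c$ over $L$.

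Several ingredients are borrowed. The recursion on differents in the first step and the computation of cohomology by toric towers are due to Faltings \cite{Fa88,Fa02}. The control of such cohomology by the generic points of the special fiber appears, in a qualitative form, in work of He \cite{He}. The third step is a variant of Fontaine's method of approximate solutions \cite{Fo85}, which is applied over Kummer extensions in \cite{Ab,Ha,CL,Co}.

Section 1 gathers the facts on ramification that we use. Sections 2, 3 and 4 carry out the three steps. In Section 5, we deduce Theorem \ref{main} and Corollary \ref{tower} by means of alterations, and we discuss optimality.

\section{Preliminaries on the ramification of local fields}

\subsection{}
All valuations are normalized by $v(p)=1$. For $a\in\bQ$, we write $p^a$ for an element of valuation $a$. Let $F$ be a complete discrete valuation field of mixed characteristic $(0,p)$. Let $G_F^a$ and $G^a_{F,\log}$ be the two filtrations of Abbes and Saito \cite{AS}. For a finite $G_F$-set $V$, put
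\begin{align*}
\lambda_F(V)&=\inf\{a>0\;;\;G_F^{e_Fa}\text{ acts trivially on }V\},\\
\rho_F(V)&=\inf\{a>0\;;\;G_{F,\log}^{e_Fa}\text{ acts trivially on }V\}.
\end{align*}
For a finite \'etale $F$-algebra $E$, we write $\lambda(E/F)$ and $\rho(E/F)$ for the invariants of $\mathrm{Hom}_F(E,\overline F)$. By \cite[3.7, 3.15]{AS}, we have
\begin{equation}\label{lognonlog}
\rho_F(V)\leq\lambda_F(V)\leq\rho_F(V)+1.
\end{equation}
Moreover, $\lambda$ is unchanged by unramified extensions, $\rho$ does not increase under finite extensions, and the logarithmic filtration is the classical one if the residue field is perfect. A bound on $\lambda_F$ or $\rho_F$ passes to products, subsets and quotients.

\subsection{}\label{tube}
Let $A=\sO_F[x_1,\dots,x_n]/\mathfrak a$ be a finite flat $\sO_F$-algebra with \'etale generic fiber. For $a\in\bQ_{>0}$, its \emph{tube of radius $a$} is the affinoid subdomain of the unit polydisc defined by $v(f)\geq a$ for $f\in\mathfrak a$. Let $\pi_0^a(A)$ be its set of geometric connected components. It is functorial in $A$. If $A$ is normal, then $\pi_0^a(A)$ is the quotient of $\mathrm{Hom}(A,\overline F)$ by $G_F^{e_Fa}$ \cite[\S3.1]{AS}. Applying this to the normalization of $A$, we obtain in general:
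\begin{equation}\label{criterion}
\text{if }\mathrm{Hom}(A,\overline F)\to\pi_0^a(A)\text{ is injective, then }\lambda(A[1/p]/F)\leq a.
\end{equation}
For instance, let $t\in\sO_F$ with $v(t)\leq1$. If $v(y^{p^m}-1)>m+\frac1{p-1}$, then $v(y-\zeta)>\frac1{p-1}$ for a unique $\zeta\in\mu_{p^m}$. So the tubes of $\sO_F[x]/(x^{p^m}-t)$ of radius $a>m+2$ separate the roots, and
\begin{equation}\label{kummer}
\lambda\big(F[x]/(x^{p^m}-t)\big/F\big)\leq m+2.
\end{equation}

\subsection{}
We need three classical facts for a field $K$ with perfect residue field. Let $L/K$ be a finite Galois extension. For every finite $G_K$-set $V$, we have
\begin{equation}\label{herbrand}
\rho_K(V)\leq\rho(L/K)+\rho_L(V).
\end{equation}
Indeed, for $u>u_0=e_K\rho(L/K)$, we have $G^u_{K,\log}=G_{L,\log}^{\psi(u)}$, and the Herbrand function satisfies $\psi(u)\geq(e_L/e_K)(u-u_0)$ \cite[IV]{Se68}. Next,
\begin{equation}\label{abelian}
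\rho(L/K)\leq a+\tfrac1{p-1}\quad\text{if }\mathrm{Gal}(L/K)\text{ is abelian and killed by }p^a.
\end{equation}
To see this, we may assume that the residue field is algebraically closed. It then follows from local class field theory \cite{Se61}, since the $p^a$-th power map identifies the unit groups $U^j$ and $U^{j+ae_K}$ for $j>e_K/(p-1)$. Finally, if $\mu_{p^a}\subset K$ and $\pi$ is a uniformizer, then
\begin{equation}\label{lower}
\rho\big(K(\pi^{1/p^a})/K\big)\geq a.
\end{equation}
Indeed, $e_K$ times the valuation of the different is $ae_K+1-p^{-a}$. It is also the integral of $1-1/\sharp\mathrm{Gal}^u$ over $u\geq-1$, which is at most $(1-p^{-a})(1+e_K\rho)$.

\begin{lemma}\label{devissage}
Let $V$ be a finite $G_K$-module.
\begin{itemize}
\item[(i)] If the image of the wild inertia has order $p^s$, then $\rho_K(V)\leq2s$.
\item[(ii)] If $V=V^0\supset\dots\supset V^n=0$ is a $G_K$-stable filtration with $pV^j\subset V^{j+1}$, then $\rho_K(V)\leq\max_j\rho_K(V^j/V^{j+1})+\nu(n)$.
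\end{itemize}
\end{lemma}

\begin{proof}
Part (i) follows from \eqref{herbrand} and \eqref{abelian}. For (ii), let $E_a$ be the group of endomorphisms of $V$ sending each $V^j$ into $V^{j+a}$. For $a\geq1$, let $H_a$ be the intersection of $1+E_a$ with the image of $G_K$. Then $H_1$ is the subgroup acting trivially on the graded pieces, and $H_n=1$. For $a\leq b\leq2a$, the map $g\mapsto g-1$ embeds $H_a/H_b$ into the additive group $E_a/E_b$, which is killed by $p^{b-a}$. We go from $1$ to $n$ in $\lceil\log_2n\rceil$ such steps. By \eqref{herbrand} and \eqref{abelian}, each step adds at most $b-a+1$ to $\rho$.
\end{proof}

\section{The different along a Kummer tower}

\subsection{}
Let $F$ be a complete discrete valuation field of mixed characteristic $(0,p)$ whose residue field has a finite $p$-basis. Let $t_0$ be a uniformizer and let $t_1,\dots,t_d\in\sO_F$ lift a $p$-basis. Choose compatible $p$-power roots and put $F_m=F(t_0^{1/p^m},\dots,t_d^{1/p^m})$. Then
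\[
\sO_{F_m}=\sO_F[x_0,\dots,x_d]/(x_j^{p^m}-t_j).
\]
For finite extensions $E'/E$ of $F$, write $\Omega_{E'/E}$ for $\Omega^1_{\sO_{E'}/\sO_E}$. We normalize lengths so that $\sO_{E'}/x$ has length $v(x)$. The module $\Omega_{E'/E}$ is generated by $d+1$ elements. Since $\sO_{E'}$ is a generically \'etale complete intersection over $\sO_E$, the length of $\Omega_{E'/E}$ is the valuation of the different. For the same reason, if $E''/E'$ is finite, the sequence
\[
0\to\Omega_{E'/E}\otimes\sO_{E''}\to\Omega_{E''/E}\to\Omega_{E''/E'}\to0
\]
is exact. For $m'>m$, the module $\Omega_{F_{m'}/F_m}$ is a sum of $d+1$ cyclic modules, each of length at least $m'-m$.

The next lemma is a form of the comparison between the conductor and the different in \cite[\S7]{AS}.

\begin{lemma}\label{omega}
If $E/F$ is a finite extension with $\lambda(E/F)\leq N$, then $p^N$ kills $\Omega_{E/F}$.
\end{lemma}

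\begin{proof}
Write $\sO_E$ as a quotient of $\sO_F[x_1,\dots,x_n]$, and let $B$ be the completion of this ring at the corresponding maximal ideal. As $B$ and $\sO_E$ are regular, we have $\sO_E=B/(f_1,\dots,f_n)$. The ring $B$ is finite flat of degree $[E:F]$ over $\sO_F[[f_1,\dots,f_n]]$. Let $a>N$ be rational. The tube of radius $a$ is finite flat of degree $[E:F]$ over the polydisc $\{v(f_l)\geq a\}$, and it has $[E:F]$ geometric components. Hence each component is isomorphic to this polydisc. The functions $x_j$ are bounded by $1$ on it, so Cauchy's inequality gives $v(\partial x_j/\partial f_l)\geq-a$ at the origin. Therefore $p^a$ kills the cokernel of the Jacobian matrix $(\partial f_l/\partial x_j)$, which is $\Omega_{E/F}$. Now let $a$ tend to $N$.
\end{proof}

\begin{proposition}\label{decay}
Let $N\geq0$ be an integer and let $E\subset\overline F$ be a finite extension of $F$ with $\lambda(E/F)\leq N$. Put $E_m=EF_m$ and let $\delta_m$ be the valuation of the different of $E_m/F_m$. If $0<\theta\leq1$ and $k\geq(d+2)(2d+1+\ln(1/\theta))$, then $\delta_{N+k}\leq\theta$.
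\end{proposition}

\begin{proof}
By \eqref{kummer}, we have $\lambda(E_N/F)\leq N+2$. By Lemma \ref{omega}, the length of $\Omega_{E_N/F}$ is at most $(d+1)(N+2)$. The length of $\Omega_{F_N/F}$ is at least $(d+1)N$. Hence
\begin{equation}\label{start}
\delta_N\leq2d+2.
\end{equation}
We now follow the proof of \cite[I, Th.~1.2]{Fa88}. Consider the map
\[
\alpha:\Omega_{E_m/F_m}\otimes\sO_{E_{m+1}}\longrightarrow\Omega_{E_{m+1}/F_{m+1}}.
\]
Its source is a submodule of $\Omega_{E_{m+1}/F_m}$, and its target is the quotient of $\Omega_{E_{m+1}/F_m}$ by $\Omega_{F_{m+1}/F_m}\otimes\sO_{E_{m+1}}$. The $p$-torsion of this last submodule has length $d+1$, so it is the whole $p$-torsion of $\Omega_{E_{m+1}/F_m}$. Thus $\alpha$ kills the $p$-torsion of its source, and $\ker\alpha$ has length at least $\min(1,\delta_m)$.

The dual of $B=\sO_{E_m}\otimes_{\sO_{F_m}}\sO_{F_{m+1}}$ for the trace form over $\sO_{F_{m+1}}$ is $p^{-\delta_m}B$. It contains the dual of the normalization of $B$, which has $p^{-\delta_{m+1}}\sO_{E_{m+1}}$ as a factor. So, if $c\in E_{m+1}$ has valuation $\delta_m-\delta_{m+1}$, the image $B'$ of $B$ in $\sO_{E_{m+1}}$ contains $c\sO_{E_{m+1}}$. In $\operatorname{coker}\alpha=\Omega^1_{\sO_{E_{m+1}}/B'}$, we get $c\,dx=d(cx)=0$ for all $x$. Hence $\operatorname{coker}\alpha$ has length at most $(d+1)(\delta_m-\delta_{m+1})$.

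The difference between the lengths of $\ker\alpha$ and $\operatorname{coker}\alpha$ is $\delta_m-\delta_{m+1}$. We obtain
\[
\delta_{m+1}\leq\delta_m-\frac{\min(1,\delta_m)}{d+2}.
\]
By \eqref{start}, we have $\delta_m\leq1$ for $m=N+(d+2)(2d+1)$. Each further step multiplies $\delta_m$ by at most $\exp(-1/(d+2))$.
\end{proof}

\section{Cohomology of coverings with bounded ramification}

\subsection{}\label{pairs}
Let $\pi$ be a uniformizer of $K$ and let $C$ be the completion of $\oK$. A \emph{semi-stable pair} $(X,D)$ of relative dimension $d$ consists of an $\sO_K$-scheme $X$ of finite type and a divisor $D$ such that, \'etale locally, $X$ is \'etale over
\[
\spec\sO_K[t_0,\dots,t_d]/(t_0\cdots t_a-\pi)
\]
and $D$ is defined by $t_{a+1}\cdots t_b$, for some $0\leq a\leq b\leq d$. Replacing some $t_j$ by $t_j+1$ and shrinking, we may assume that $t_{b+1},\dots,t_d$ are invertible. An affine \'etale $X$-scheme with such coordinates is called a \emph{chart}.

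In this section, $(X,D)$, $\sF$, $r$, $h$ and $k$ are as in Theorem \ref{semistable}. Put
\[
\eta=\frac1{20p(d+1)},\qquad N_0=\lceil\max(r,h)\rceil+1,\qquad M=N_0+(4d+3)(2k+2).
\]
By the choice of $k$, Proposition \ref{decay} applies with $\theta=\eta/4$, and we have $2p^{-k}\leq\eta/4$. Let $L\subset\oK$ be the splitting field of $x^{p^M}-\pi$.

\subsection{}
For $U\to X$ \'etale, separated and of finite type, put $U^\circ=U\times_XX^\circ$. We say that a finite \'etale morphism $W\to U^\circ$ has \emph{level $\leq N$} if
\begin{itemize}
\item[(1)] it satisfies $\lambda\leq N$ over the completed local field at each generic point of the special fiber of $U$;
\item[(2)] its ramification indices along $D_K$ have $p$-adic valuation at most $N$.
\end{itemize}
Let $\cC_N$ be the category of such pairs $(U,W)$. It has a final object $(X,X^\circ)$ and is stable under fiber products. We endow it with the topology generated by the finite families of the following two types:
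\begin{itemize}
\item[(a)] $\{(U_\alpha,W\times_UU_\alpha)\to(U,W)\}$, where the $U_\alpha$ cover $U$;
\item[(b)] $\{(U,W_\alpha)\to(U,W)\}$, where the $W_\alpha$ cover $W$.
\end{itemize}
For $N\leq N'$, the inclusion $\cC_N\subset\cC_{N'}$ preserves finite limits and coverings. By \eqref{lognonlog}, the sheaf $\sF$ is trivialized by a covering of $X^\circ$ of level $\leq N_0$.

\subsection{}
Let $\cX$ be the adic space associated to $X_C$ and let $j:X^\circ\to X_K$ be the open immersion. Consider the \'etale sheaf $\sG=j_!\sF\otimes\sO^+/p$ on $\cX$. It carries the Frobenius $\varphi$ of $\sO^+/p$. The formation of $\sO^+/p$ commutes with \'etale and finite pull-backs, as one sees on stalks.

For $(U,W)$ as above, let $\overline W$ be the normalization of $U$ in $W$. Let $\cW$ be the generic fiber of the $p$-adic completion of $\overline W\otimes_{\sO_K}\sO_C$. Put
\[
\sK(U,W)=R\Gamma(\cW_{\text{\'et}},\sG|_{\cW}).
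\]
Using functorial resolutions, we view $\sK$ as a complex of presheaves in non-negative degrees. It satisfies descent for families of type (a), because normalization commutes with \'etale base change. It also satisfies descent for families of type (b). Indeed, the corresponding \v Cech complex of sheaves on $\cW$ is a resolution of $\sG$ away from $D$, and all its stalks vanish over $D$. As both types of families are stable under base change, we get
\begin{equation}\label{descent}
R\Gamma(\cC_N,\sK)=\sK(X,X^\circ)=R\Gamma(\cX,\sG).
\end{equation}

Let $I(W_L)$ be the ideal of those global functions on the normalization of $U$ in $W\otimes_KL$ which vanish on the inverse image of $D_K$. Define presheaves
\[
P_L(U,W)=\Gamma(W,\sF)\otimes_{\Gamma(W,\bF_p)}I(W_L)/p,\qquad P=P_L\otimes_{\sO_L}\sO_{\oK}.
\]
An element of $I(W_L)$ gives a section of $\sO^+/p$ on $\cW$ whose stalks over $D$ vanish. We thus have an $\sO_{\oK}$-linear morphism $P\to\sK$, compatible with Frobenius and with the action of $G_L$. Let $Q$ be its cone. We have $H^tQ=0$ for $t<-1$.

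\begin{proposition}\label{efface}
Let $N$ be an integer with $N_0\leq N\leq M-2k-2$ and let $(U,W)\in\cC_N$. There is a covering $\{(U',W')\to(U,W)\}$ in $\cC_{N+2k+2}$ such that all the maps $H^tQ(U,W)\to H^tQ(U',W')$ are killed by $p^\eta$.
\end{proposition}

\begin{proof}
\emph{Step 1: the covering.} If $p$ is invertible on $U$, then $Q(U,W)=0$. We may therefore assume that $U=\spec R$ is a chart. We may also assume that $W$ trivializes $\sF$, and then that $\sF=\bF_p$.

Let $q$ be prime to $p$ and such that the ramification indices of $W$ along $D_K$ divide $qp^N$. The ring $R'=R[t_{a+1}^{1/q},\dots,t_b^{1/q}]$ is \'etale over $R$ at the generic points of the special fiber, and it has coordinates of the same shape as $R$. We replace $W$ by $W\otimes_RR'$, which does not change the level. From now on we regard $W$ as a scheme over $R'$, and we write $R$ and $t_j$ for $R'$ and its coordinates.

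For $s\geq0$, put $R_s=R[x_0,\dots,x_d]/(x_j^{p^s}-t_j)$ and $W_s=W\otimes_RR_s$. The element $\pi_s=x_0\cdots x_a$ is a $p^s$-th root of $\pi$, and $R_s$ is a regular semi-stable algebra over the ring of integers of $K_s=K(\pi_s)$. Put $m=N+k$. By \eqref{kummer}, the covering $W_{m+k}$ has level $\leq N+2k+2$. It suffices to show that $p^\eta$ kills
\begin{equation}\label{restriction}
H^tQ(U,W_m)\longrightarrow H^tQ(U,W_{m+k}).
\end{equation}
As $L$ contains the conjugates of $K_{m+k}$, the two sides decompose according to the embeddings of $K_m$ and of $K_{m+k}$ into $\oK$. We fix an embedding of $\bigcup_sK_s$ into $\oK$, and we only consider the corresponding summands.

Let $S$ be the normalization of $R_m$ in $W_m$. By Abhyankar's lemma and the purity of the branch locus, $S[1/p]$ is \'etale over $R_m[1/p]$. At a generic point of the special fiber of $R$, one of the $t_j$ is a uniformizer and the others lift a $p$-basis. By Proposition \ref{decay}, the different of $S$ over $R_m$ has valuation at most $\eta/4$ at each height one prime containing $p$. Let $S^\vee\subset S[1/p]$ be the dual of $S$ for the trace form over $R_m$. Since $S$ is normal, we get
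\begin{equation}\label{dual}
\pi_m^lS^\vee\subset S\quad\text{for an integer }l\text{ with }v(\pi_m^l)\leq\eta/4+p^{-m}.
\end{equation}

\emph{Step 2: the normalization at infinite level.} Put $A_s=R_s\otimes_{\sO_{K_s}}\sO_{\oK}$ and $A_\infty=\bigcup_sA_s$. The ring $A_\infty$ is integrally closed in $A_\infty[1/p]$, and its $p$-adic completion is perfectoid. The group $\Gamma\simeq\bZ_p^d$ of the tower $A_\infty/A_m$ acts on the roots of the $t_j$ by roots of unity. Let
\[
\Phi=\bigoplus_\beta A_mt^\beta\subset A_\infty,\qquad\beta\in\{0\}\times\big(\bZ[1/p]\cap[0,p^{-m})\big)^d.
\]
The group $\Gamma$ acts on the summands by pairwise distinct characters $\chi_\beta$, and $\Phi$ is flat over $R_m$.

We claim that $\pi_mA_\infty\subset\Phi$. The $A_m$-module $A_\infty$ is generated by the monomials $t^\alpha$ with $\alpha\in\bZ[1/p]_{\geq0}^{d+1}$. Choose $y\in\bZ[1/p]\cap[0,p^{-m})$ with $\alpha_0+y\in p^{-m}\bZ$. Then $\pi^yt^\alpha=(t_0\cdots t_a)^yt^\alpha$ lies in $\Phi$, and $\pi^y$ divides $\pi_m$. This proves the claim.

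Let $T$ be the integral closure of $A_\infty$ in the finite \'etale $A_\infty[1/p]$-algebra $S\otimes_{R_m}A_\infty[1/p]$. For $x\in T$, the map $y\mapsto\mathrm{Tr}(xy)$ sends $S$ into $A_\infty$. Hence $\pi_mx$ belongs to $\mathrm{Hom}_{R_m}(S,\Phi)=S^\vee\otimes_{R_m}\Phi$. From \eqref{dual} and $2p^{-m}\leq\eta/4$, we deduce
\[
p^{\eta/2}T\subset S\otimes_{R_m}\Phi\subset T.
\]
Put $f=t_{a+1}\cdots t_b$. Let $I$ be the intersection of $T$ with the radical of $fT[1/p]$, and let $J=I\cap(S\otimes\Phi)$. Since $I[1/p]$ is stable under $\Gamma$, the module $J$ is the direct sum of its $\chi_\beta$-eigenspaces $J_\beta$. We have
\begin{equation}\label{sandwich}
p^{\eta/2}I\subset J=\bigoplus_\beta J_\beta\subset I.
\end{equation}
If $\chi_\beta$ has order dividing $p^s$ with $s\leq k$, then $t^\beta\in R_{m+s}$. The reduced inverse image of $D_K$ stays reduced over $\oK$, so in this case
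\begin{equation}\label{finitelevel}
J_\beta\subset I(W_{m+s,L})\otimes_{\sO_L}\sO_{\oK}\subset I.
\end{equation}

\emph{Step 3: reduction to group cohomology.} Let $\cW_s$ be the adic space attached to $W_s$ and to our embedding. For $s\geq m$, the finite map $\cW_s\to\cW_m$ is a torsor under $\Gamma/p^{s-m}\Gamma$ away from $D$, and $\sG$ vanishes over $D$. Hence
\[
R\Gamma(\cW_m,\sG)=R\Gamma\big(\Gamma,\varinjlim_sR\Gamma(\cW_s,\sG)\big).
\]
The limit $\cW_\infty$ of the $\cW_s$ is finite \'etale over the affinoid perfectoid space defined by $A_\infty$. By \cite[7.9, 7.13, 7.18]{Sc12}, it is affinoid perfectoid, its cohomology is the colimit above, and $R\Gamma(\cW_\infty,\sO^+/p)$ is almost isomorphic to $T/p$. The element $f$ has compatible $p$-power roots in $T$. So its zero locus is affinoid perfectoid, and the cohomology of $\sO^+/p$ on it is almost $T/(p,f^{1/p^\infty})$. It follows that $R\Gamma(\cW_\infty,\sG)$ is almost the ideal $(f^{1/p^\infty})$ of $T/p$, placed in degree $0$. Now $I/p$ injects into $T/p$, contains this ideal, and consists of sections of $\sG$. We obtain almost isomorphisms
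\[
R\Gamma(\Gamma,I/p)\to R\Gamma(\cW_m,\sG),\qquad R\Gamma(p^k\Gamma,I/p)\to R\Gamma(\cW_{m+k},\sG),
\]
which are compatible with restriction.

\emph{Step 4: conclusion.} Let $t\geq0$ and $y\in H^t(\Gamma,I/p)$. By \eqref{sandwich}, the class $p^{\eta/2}y$ comes from $\bigoplus_\beta H^t(\Gamma,J_\beta/p)$. If $\chi_\beta$ has order at least $p^k$, some element of $\Gamma$ acts on $J_\beta$ by a primitive $p^k$-th root of unity $\zeta$. Then $\zeta-1$ kills $H^t(\Gamma,J_\beta/p)$, and $v(\zeta-1)\leq2p^{-k}\leq\eta/4$. Hence $p^{3\eta/4}y$ comes from the summands on which $p^{k-1}\Gamma$ acts trivially.

On such a summand, restriction from $p^{k-1}\Gamma$ to $p^k\Gamma$ is identified with the multiplication by $p^t$ on $\mathrm{Hom}(\bigwedge^t\bZ_p^d,J_\beta/p)$. It is therefore zero for $t>0$. For $t=0$, the class $p^{3\eta/4}y$ comes from $P(U,W_{m+k})$ by \eqref{finitelevel}. By Step 3, the map \eqref{restriction} is thus killed by $p^\eta$ for all $t\geq0$.

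It remains to treat $H^{-1}Q=\ker(P\to H^0\sK)$. Let $x\in I(W_{m,L})\otimes\sO_{\oK}$ have zero image in $H^0(\cW_m,\sG)$. By Step 3, we have $p^{\eta/2}x\in pI$. By \eqref{sandwich}, we get $p^\eta x\in pJ$. As $x$ is fixed by $\Gamma$, we have $p^\eta x\in pJ_0$. By \eqref{finitelevel} with $s=0$, the element $p^\eta x$ vanishes in $P(U,W_m)$.
\end{proof}

\begin{corollary}\label{global}
Let $0\leq i\leq2d$. There exist an $\sO_L$-module $H$, an additive map $\varphi:H\to H$, and an $\sO_L$-linear map $H\to H^i(\cX,\sG)^{G_L}$ commuting with $\varphi$, such that
\[
H\otimes_{\sO_L}\sO_C\longrightarrow H^i(\cX,\sG)
\]
has kernel killed by $p^{(i+1)\eta}$ and cokernel killed by $p^{(i+2)\eta}$.
\end{corollary}

\begin{proof}
Put $\kappa=2k+2$. Let $\sH^t_N$ be the sheaf on $\cC_N$ associated to $H^tQ$. Consider the spectral sequence
\[
E_2^{s,t}=H^s(\cC_N,\sH^t_N)\Longrightarrow H^{s+t}(\cC_N,Q),\qquad s\geq0,\ t\geq-1.
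\]
For $N_0\leq N\leq M-\kappa$, Proposition \ref{efface} shows that $p^\eta$ kills the natural map from $\sH_N^t$ to the restriction of $\sH^t_{N+\kappa}$. So it kills the transition maps on the $E_2$-terms. Hence $p^\eta$ times the transition map $H^l(\cC_N,Q)\to H^l(\cC_{N+\kappa},Q)$ raises the filtration by one. This filtration has at most $l+2$ graded pieces. Therefore $p^{(l+2)\eta}$ kills
\begin{equation}\label{transition}
H^l(\cC_N,Q)\longrightarrow H^l(\cC_{N+(l+2)\kappa},Q),
\end{equation}
as long as both levels lie between $N_0$ and $M$.

Put $N_1=N_0+(i+2)\kappa$ and $N_2=N_1+(i+1)\kappa$, so that $N_2\leq M$. Let $H$ be the image of $H^i(\cC_{N_1},P_L)\to H^i(\cC_{N_2},P_L)$. It is killed by $p$, it carries a Frobenius, and it maps to $H^i(\cX,\sG)^{G_L}$ by \eqref{descent}. The sites $\cC_N$ are coherent, and $\sO_{\oK}$ is a filtered union of finite free $\sO_L$-modules. Hence $H\otimes\sO_C=H\otimes\sO_{\oK}$ is the image of $H^i(\cC_{N_1},P)$ in $H^i(\cC_{N_2},P)$. We have exact sequences
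\[
H^{i-1}(\cC_N,Q)\to H^i(\cC_N,P)\to H^i(\cX,\sG)\to H^i(\cC_N,Q).
\]
The bound on the cokernel follows from \eqref{transition} with $(l,N)=(i,N_0)$. The bound on the kernel follows from \eqref{transition} with $(l,N)=(i-1,N_1)$.
\end{proof}

\section{Bound for the wild ramification on a semi-stable pair}

\begin{proposition}\label{fontaine}
Put $\varepsilon=1/(10p)$ and let $b\in[9/10,1]$ be rational. Let $L/K$ be a finite extension with $(p-1)/e_L\leq\varepsilon$, and let $V$ be a finite $\bF_p[G_L]$-module. Let $H$ be an $\sO_L$-module with an additive map $\varphi:H\to H$. Let
\[
\iota:H\longrightarrow(V\otimes\sO_C/p^b)^{G_L}
\]
be an $\sO_L$-linear map carrying $\varphi$ to the Frobenius of $\sO_C/p^b$. Assume that $p^\varepsilon$ kills the kernel and the cokernel of $H\otimes\sO_C\to V\otimes\sO_C/p^b$. Then $\rho_L(V)\leq1$.
\end{proposition}

\begin{proof}
Choose a basis of $V$ and let $\varrho:G_L\to\mathrm{GL}_n(\bF_p)$ be the action. For a matrix $Y$, let $Y^{(p)}$ be the matrix of the $p$-th powers of its entries.

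Lifts of finitely many elements of $\iota(H)$, together with $p^b\sO_C^n$, span a lattice containing $p^\varepsilon\sO_C^n$. Since $b>\varepsilon$, Nakayama's lemma shows that $n$ of these lifts form a basis of this lattice. Say they lift $\iota(h_1),\dots,\iota(h_n)$, and let $Y$ be the matrix having them as columns. Then $p^\varepsilon Y^{-1}$ is integral. By the assumption on the kernel, $p^{2\varepsilon}\varphi(h_j)$ lies in $\sum_l\sO_Ch_l\subset H\otimes\sO_C$.

Choose $\mu\in\sO_L$ with $2\varepsilon\leq(p-1)v(\mu)\leq3\varepsilon$. By faithful flatness, we have $\mu^{p-1}\varphi(h_j)=\sum_lh_la_{lj}$ for a matrix $A=(a_{lj})$ with entries in $\sO_L$. Put $Z=\mu Y$ and $\varepsilon'=4\varepsilon$. Then $p^{\varepsilon'}Z^{-1}$ is integral, and for $\sigma\in G_L$,
\begin{equation}\label{approx}
Z^{(p)}\equiv ZA,\qquad\varrho(\sigma)\sigma(Z)\equiv Z\pmod{p^b}.
\end{equation}
We have $Z^{(p)}(p^{\varepsilon'}Z^{-1})^{(p)}\equiv p^{p\varepsilon'}$ modulo $p$, and $p\varepsilon'<1$. So $p^{p\varepsilon'}(Z^{(p)})^{-1}$ is integral.

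Let $x=(x_1,\dots,x_n)$ be a row of variables and put $B=\sO_L[x]/(x^{(p)}-xA)$. This algebra is free of rank $p^n$. Let $\Theta$ be the subdomain of the unit polydisc defined by $x^{(p)}\equiv xA$ modulo $p^b$. For $x\in\Theta(C)$, put $y=xZ^{-1}$. Its entries have valuation at least $-\varepsilon'$. Hence
\[
x^{(p)}\equiv y^{(p)}Z^{(p)}\pmod{p^{1-p\varepsilon'}},\qquad xA\equiv yZ^{(p)}\pmod{p^{b-\varepsilon'}}.
\]
It follows that $y^{(p)}\equiv y$ modulo $p^{b-2p\varepsilon'}$, where $b-2p\varepsilon'\geq1/10$. So $y$ is integral, and it is congruent modulo $p^{1/10}$ to a unique row $\bar y\in\bF_p^n$.

The fibers of $x\mapsto\bar y$ divide $\Theta_C$ into $p^n$ disjoint affinoid subdomains. None is empty, since $wZ\in\Theta(C)$ for $w\in\bZ^n$. The map $x\mapsto x^{(p)}-xA$ is finite and flat from $\Theta_C$ to a polydisc. So each of these subdomains contains a point of $\spec B$. As $B$ has rank $p^n$, its generic fiber is \'etale and $x\mapsto\bar y$ is a bijection from $\mathrm{Hom}(B,\oK)$ to $\bF_p^n$. By \eqref{approx}, it sends $\sigma(x)$ to $\bar y\varrho(\sigma)^{-1}$. Thus the $G_L$-set $\mathrm{Hom}(B,\oK)$ is the dual of $V$, and it injects into $\pi_0^b(B)$. From \eqref{criterion} and \eqref{lognonlog}, we get $\rho_L(V)\leq b\leq1$.
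\end{proof}

\subsection{}\label{primitive}
We use the primitive comparison theorem in the following form \cite[Th.~3.13]{Sc13}. Let $Y$ be a proper $C$-scheme and let $\sF$ be a constructible sheaf of $\bF_p$-modules on $Y$. Then the kernel and the cokernel of the natural map
\[
H^i(Y,\sF)\otimes\sO_C/p\longrightarrow H^i(Y^{\mathrm{ad}},\sF\otimes\sO^+/p)
\]
are killed by the maximal ideal of $\sO_C$.

\begin{proof}[Proof of Theorem \ref{semistable}]
We keep the notation of Section 3. We may assume that $0\leq i\leq2d$. Put $V=H^i_c(X^\circ_{\oK},\sF)$. The map $V\otimes\sO_C/p\to H^i(\cX,\sG)$ of \ref{primitive} is injective, because no non-zero element of $\sO_C/p$ is killed by the maximal ideal.

Let $y\in H^i(\cX,\sG)$ and let $\theta\in(0,\eta]$ be rational. The element $p^\theta y$ lies in $V\otimes\sO_C/p$. It is divisible there by $p^{\theta'}$ for every $\theta'<\theta$, hence by $p^\theta$. The quotient is well defined modulo $p^{1-\eta}$ and does not depend on $\theta$. This defines an $\sO_C$-linear surjection
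\[
H^i(\cX,\sG)\longrightarrow V\otimes\sO_C/p^{1-\eta}
\]
whose kernel is killed by $p^\eta$. It commutes with $G_K$. It also commutes with $\varphi$, as one sees by taking $\theta=\eta/p$.

We compose it with the map of Corollary \ref{global}. The kernel and the cokernel of the composite are killed by $p^{(i+2)\eta}$, and $(i+2)\eta\leq1/(10p)$. Moreover $e_L\geq p^M\geq10p^2$. So Proposition \ref{fontaine} applies with $b=1-\eta$ and gives $\rho_L(V)\leq1$. By \eqref{kummer}, we have $\rho(L/K)\leq M+2$. By \eqref{herbrand}, we conclude that
\[
\rho_K(V)\leq M+3\leq\max(r,h)+(4d+3)(2k+2)+5.\qedhere
\]
\end{proof}

\section{Ramification for arbitrary varieties and for $p$-adic towers}

\begin{lemma}\label{points}
In the situation of Theorem \ref{semistable}, we have $r\leq\rho(\sF)+1$ and $h\leq\rho(\sF)$.
\end{lemma}

\begin{proof}
Let $F$ be the completed local field at a generic point of the special fiber. By Saito \cite[\S1.1, \S4.2]{Sa}, there is an extension of complete discrete valuation fields $F'/F$ of ramification index $1$, with perfect residue field, such that $G^a_{F'}$ and $G^a_F$ have the same image in every finite quotient of $G_F$ for all $a>1$. The field $F'$ defines a point of $X^\circ(F')$. By \eqref{lognonlog}, we get $\rho_F(\sF)\leq\lambda_F(\sF)\leq\rho_{F'}(\sF)+1$. This proves the first inequality.

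Let $n$ be the order of the local monodromy along a component of $D_K$. Take a smooth curve meeting this component transversally at a closed point $z$ lying on no other component. Let $t$ be a coordinate on this curve at $z$. By Abhyankar's lemma, the local monodromy along the curve at $z$ also has order $n$. After extracting an $n$-th root of $t$, the sheaf $\sF$ extends to a locally constant sheaf at $z$. Choose a finite extension $K'/K$ which contains $\mu_n$, over which $z$ is rational, and whose Galois group acts trivially on the stalk at $z$ of this extension. On a punctured \'etale neighborhood of the $K'$-point $z$, the sheaf $\sF$ is then given by the torsor of $n$-th roots of $t$ and a faithful representation of $\mu_n$.

Let $\pi'$ be a uniformizer of $K'$. By the implicit function theorem, this neighborhood has a $K'$-point with $t=\pi'^{\,1+ln}$ for $l$ large. The stalk of $\sF$ at this point cuts out $K'(\pi'^{1/n})$. By \eqref{lower}, we obtain $v(n)\leq\rho(\sF)$.
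\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
\emph{Step 1.} Assume that $n=1$ and that $\sF$ is locally constant. By Nagata's compactification theorem and de Jong's theorem \cite[Th.~6.5]{dJ}, every separated $K$-scheme of finite type is the image of a proper morphism from a finite disjoint union of schemes $X_\alpha^\circ$, where $(X_\alpha,D_\alpha)$ is a projective semi-stable pair over the ring of integers of a finite extension $K_\alpha$ of $K$. Applying this to the successive coskeleta as in \cite[6.2]{De}, we obtain a proper hypercovering $Y_\bullet\to X$ whose terms are of this form. It does not depend on $\sF$. Cohomological descent gives a $G_K$-equivariant spectral sequence
\[
E_1^{s,t}=H^t_c(Y_{s,\oK},\sF)\Longrightarrow H^{s+t}_c(X_{\oK},\sF).
\]
Only the terms with $s\leq2\dim X$ contribute to the abutment. They involve finitely many pairs $(X_\alpha,D_\alpha)$. Let $d$ bound their relative dimensions and let $K'/K$ be a finite Galois extension containing the fields $K_\alpha$.

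By its definition, $\rho(\sF)$ does not increase under pull-back. By Theorem \ref{semistable} and Lemma \ref{points}, the $G_{K_\alpha}$-module $H^t_c(X^\circ_\alpha\otimes_{K_\alpha}\oK,\sF)$ satisfies $\rho_{K_\alpha}\leq\rho(\sF)+1+c(p,d)$. The $G_{K'}$-module $E_1^{s,t}$ is a direct sum of conjugates of restrictions of such modules. By \eqref{herbrand}, we get
\[
\rho_K(E_1^{s,t})\leq\rho(\sF)+1+c(p,d)+\rho(K'/K)\qquad(s\leq2\dim X).
\]
The group $H^i_c(X_{\oK},\sF)$ has a filtration with at most $2\dim X+1$ graded pieces, which are subquotients of these terms. Lemma \ref{devissage} (ii) then gives the theorem in this case.

\emph{Step 2.} Assume only that $n=1$. Then $H^i_c(X_{\oK},\sF)$ has a filtration whose graded pieces are subquotients of the groups $H^i_c(S_{\oK},\sF)$ for $S\in\Sigma$. We conclude by Step 1 and Lemma \ref{devissage} (ii). This defines $c(X,\Sigma)$.

\emph{Step 3.} For general $n$, let $V^j$ be the image of $H^i_c(X_{\oK},p^j\sF)$ in $H^i_c(X_{\oK},\sF)$. Then $pV^j\subset V^{j+1}$ and $V^n=0$. The quotient $V^j/V^{j+1}$ is a subquotient of $H^i_c(X_{\oK},p^j\sF/p^{j+1}\sF)$. Since $\rho(p^j\sF/p^{j+1}\sF)\leq\rho(\sF)$, the theorem follows from Step 2 and Lemma \ref{devissage} (ii).
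\end{proof}

\begin{proof}[Proof of Corollary \ref{tower}]
Let $\sF$ be the direct image of $\bZ/p^n$ under $X_m\to X$. It is locally constant, and $H^i_c(X_{m,\oK},\bZ/p^n)=H^i_c(X_{\oK},\sF)$. A Galois element acting trivially on a stalk of $\sT/p^m$ acts trivially on the corresponding stalk of $\sF$. Applying Lemma \ref{devissage} (ii) to the stalks of $\sT/p^m$, we get $\rho(\sF)\leq\rho(\sT/p)+\nu(m)$. We conclude by Theorem \ref{main}, since $\nu(m)+\nu(n)\leq m+n+\log_2(mn)$.
\end{proof}

\begin{example}\label{sharp}
Let $E$ be the Tate curve with period $\pi$. Put $X=E\setminus\{0\}$ and let $X_m=E\setminus E[p^m]$, mapping to $X$ by multiplication by $p^m$. This is a tower as in Corollary \ref{tower}, attached to an extension of $\bZ_p$ by the Tate module of $E$. The group $H^1_c(X_{m,\oK},\bZ/p^n)$ is dual to $H^1(X_{m,\oK},\mu_{p^n})$. The latter maps onto the group of divisors of degree $0$ on $E[p^m]$ with coefficients in $\bZ/p^n$. The fiber over $(z)-(0)$ is the set of points $z'$ with $p^nz'=z$. Hence the field cut out by $H^1_c(X_{m,\oK},\bZ/p^n)$ contains $K(E[p^{m+n}])$, and in particular $K(\mu_{p^{m+n}})$. For $K=\bQ_p$, we obtain
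\[
\rho_K\big(H^1_c(X_{m,\oK},\bZ/p^n)\big)\geq m+n-1.
\]
So the contributions of $\rho(\sF)$ and of $n$ in Theorem \ref{main} do add up, and neither can be multiplied by a factor smaller than $1$.
\end{example}

\begin{remark}\label{nolocal}
For $\ell\neq p$, the bound of \cite{HT} holds for the nearby cycles themselves. Theorem \ref{semistable} has no such refinement. Let $X=\mathbb P^1_{\sO_K}$, with coordinate $t$. The stalk of $R^1\Psi\mu_p$ at the origin of the special fiber contains the Kummer classes of $1+at$ for $a\in\sO_{\oK}$. The logarithmic derivative shows that such a class determines $a$ modulo $p$. Since $G_K$ acts faithfully on $\sO_{\oK}/p$, no ramification subgroup acts trivially on this stalk.
\end{remark}

\end{document}
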